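# The Parameterized Approximation Threshold of Directed Odd Cycle Transversal

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Directed Odd Cycle Transversal (DOCT) problem asks for at most $k$ vertices that meet all odd directed cycles of a digraph. Lokshtanov, Ramanujan, Saurabh and Zehavi proved that DOCT is W[1]-hard and has a fixed-parameter tractable (FPT) 2-approximation. They also showed that, under the Parameterized Inapproximability Hypothesis (PIH), some ratio $1+\epsilon$ cannot be achieved in FPT time, and asked which of the two bounds can be improved. We improve both, and our bounds match. We give a deterministic FPT-approximation algorithm with ratio $8/7$, and we show that under PIH no FPT algorithm achieves ratio $8/7-\epsilon$ for any $\epsilon>0$.

## 1 Introduction

A vertex set of a digraph $D$ is a *directed odd cycle transversal* if it meets every directed cycle of odd length. Given $D$ and an integer $k$, the DOCT problem asks whether such a set of size at most $k$ exists. It contains undirected Odd Cycle Transversal and Directed Feedback Vertex Set as special cases, and both of these are FPT [16, 3].

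Lokshtanov, Ramanujan, Saurabh and Zehavi [12] showed that DOCT is nevertheless W[1]-hard. They gave a 2-approximation running in time $2^{O(k^2)}n^{O(1)}$, and conditionally ruled out ratio $1+\epsilon$ for a small unspecified $\epsilon>0$. Their first open question was whether the ratio 2 is optimal. Later work reduced the running time to $2^{O(k)}n^{O(1)}$ [11] and solved the arc version exactly on Eulerian digraphs [6]. To our knowledge, 2 has remained the best ratio on general digraphs. Our first result lowers it.

**Theorem 1.** *There is a deterministic algorithm that, given a digraph $D$ on $n$ vertices and an integer $k$, runs in time $f(k)n^{O(1)}$ for a computable function $f$, and either finds a directed odd cycle transversal of size at most $8k/7$ or correctly reports that there is none of size at most $k$.*

Our second result shows that $8/7$ is optimal under the hypothesis used in [12]. An instance of Binary Constraint Satisfaction (BCSP) has variables with domain $[n]$ and constraints, each of which lists the legal pairs of values for two variables. There is at most one constraint per pair of variables, and the parameter is the number of variables. The *value* of an instance is the largest fraction of constraints that one assignment satisfies.

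**Hypothesis (PIH).** *For some $\epsilon>0$, no FPT algorithm distinguishes BCSP instances of value 1 from those of value at most $1-\epsilon$.*

**Theorem 2.** *Assuming PIH, for every $\epsilon>0$, DOCT has no FPT-approximation algorithm with ratio $8/7-\epsilon$.*

The assumption in [12] is that this gap problem is W[1]-hard and that FPT ≠ W[1], which implies the form above. PIH was derived from the Exponential Time Hypothesis in [7]. A refutation of the latter has since been announced (see [4]), so we assume PIH directly. We do not know how to prove Theorem 2 from FPT ≠ W[1] alone. Theorem 1 is unconditional.

**The arc version.** The reductions in [12] between vertex deletion and arc deletion preserve solution sizes, provided that undeletable vertices are given $2k+1$ copies. Hence both theorems also hold for arc deletion.

### Our Methods

**FPT-inapproximability.** We use simplified forms of the *clocks*, *hands* and *grids* of [12]. The grids originate with Pilipczuk and Wahlström [15]. Clocks and hands select a value for a variable. A grid costs one deletion if two selected values satisfy a constraint, and two otherwise.

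A transversal can cheat by paying for extra deletions that loosen a selection. To make this expensive, we replace the three terminals of [12] by many, and join every pair of them by hands. The hands are weighted by a multi-scale distribution, of a kind used for directed cuts and orderings in [1, 8]. After normalization, selection costs 3 and satisfied grids cost $1/2$. If the instance has small value, then the grids and the loosening together cost almost 1. This gives a gap of $7/2$ against 4.

**FPT-approximation.** We apply directed flow-augmentation [10] to a lift of the digraph. This divides the arcs of an optimal solution into $h$ *hands*, which separate different terminals, and $g$ *local* arcs, which do not. We confine each hand to an interval of possible positions. Some vertices then stay with a terminal wherever the hands are placed. Let $c$ be the cost of destroying the odd closed walks among these vertices. We either shorten an interval substantially, or find solutions of sizes at most
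$$h+2g-c,\qquad \tfrac32h+c,\qquad h+2c. \tag{1}$$
Their average with weights $4/7$, $2/7$, $1/7$ is $\frac87(h+g)$.

The first solution comes from the permutation CSP framework of Hatzel et al. [9]. The main new step shows that at most $g-c$ local arcs fall outside that framework, and we pay twice for each of them. This step uses a gammoid argument where [9] uses shadow removal [14]. The other two solutions combine cuts from many disjoint choices of intervals, using Ramsey's theorem.

## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$. Digraphs may have loops and parallel arcs, and all walks are directed. A *trail* is a walk with no repeated arc. In a *labeled digraph*, each arc $a$ has a label $\ell(a)\in\mathbb Z_2$, and a walk is *odd* if its labels sum to 1. Every odd closed walk contains an odd cycle. We use the following results.

**Proposition 2.1 ([12]).** *In time $2^{O(k^2)}n^{O(1)}$ one can find a directed odd cycle transversal of size at most $2k$, or correctly report that there is none of size at most $k$.*

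**Proposition 2.2 (flow-augmentation [10]).** *Given a digraph $G$ on $n$ vertices, vertices $s,s'$ and an integer $k$, one can compute in time $2^{O(k^4\log k)}n^{O(1)}$ a family of $2^{O(k^4\log k)}(\log n)^{O(k^3)}$ sets $A\subseteq V(G)^2$ with the following property. Every minimal $s$–$s'$ arc cut of size at most $k$ is a minimum $s$–$s'$ cut of $G+A$ for some $A$ in the family. The arcs of $A$ have infinite capacity.*

A relation between two linearly ordered sets is *downward closed* if it is preserved by decreasing either coordinate. It has a *3-grid minor* if each set can be split into three intervals so that all nine products of intervals meet the relation.

**Proposition 2.3 ([9, Section 3], building on [2]).** *Consider a binary CSP with linearly ordered domains in which every constraint is downward closed, or is a partial bijection with no 3-grid minor. A satisfying assignment, if one exists, can be found in FPT time parameterized by the number of variables and constraints.*

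**Proposition 2.4 (parallel repetition [5]).** *If a projection game has value at most $\rho$, then its $j$-fold parallel repetition has value at most $(2\sqrt\rho/(1+\rho))^{j/2}$.*

## 3 Parameterized Inapproximability

In this section we prove Theorem 2. We first amplify the gap in PIH.

**Lemma 3.1.** *Assuming PIH, for every $\delta>0$, no FPT algorithm distinguishes BCSP instances of value 1 from those of value at most $\delta$.*

*Proof.* Add a variable for each constraint, ranging over its legal pairs. Replace the constraint by two that check this pair against its two variables. The result is a projection game, of value 1 in the first case of PIH and at most $1-\epsilon/2$ in the second. Apply Proposition 2.4 with a large constant $j$. The size grows polynomially, and the new parameter depends only on the old one. ∎

Fix such an instance, with $m$ constraints and domain $[n]$. We may assume that every variable $x$ occurs in $\deg(x)\ge1$ constraints. Put $w_x=\deg(x)/2m$, so that $\sum_xw_x=1$.

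### 3.1 Annotations

As in [12], we construct a labeled digraph with vertex weights, where weight $\infty$ means *undeletable*. Suppose that the finite weights are positive integers and the budget is $k$. Subdivide each even arc by an undeletable vertex, replace each vertex of weight $w$ by $\min(w,2k+1)$ twins, and forget the labels. Deleting some but not all twins of a vertex is useless. Hence, for every $b\le 2k$, transversals of weight at most $b$ exist in the annotated digraph exactly when transversals of size at most $b$ exist in the new one.

### 3.2 The Levels

Let $d$ be a large constant and $r=2^d$. We call the elements of $[r]$ *levels*. Each level $p$ has an undeletable *terminal* $t_p$. For $p<r$ we add an even arc and an odd arc from $t_p$ to $t_{p+1}$. Consequently, a walk from $t_q$ to $t_p$ with $q>p$ extends to an odd closed walk.

We define a distribution $\omega$ on the pairs $(q,p)$ with $q>p$. Choose $i\in\{0,\dots,d-1\}$ uniformly, and then choose uniformly one of the $2^i$ dyadic intervals $I\subseteq[r]$ of length $2^{d-i}$. Choose $q$ uniformly in the upper half $I^+$ of $I$, and $p$ uniformly in the lower half $I^-$. For a function $F$ on $[r]$, let $F_I$ be its average on $I$. Note that $\mathbb E_I F_I$ is the average of $F$ on $[r]$.

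**Lemma 3.2.** *If $F$ and $G$ map $[r]$ into the unit ball of a Euclidean space, then*
$$\bigl|\mathbb E_{(q,p)\sim\omega}\langle F(q),G(p)\rangle-\mathbb E_I\langle F_I,G_I\rangle\bigr|\le 2/\sqrt d.$$

*Proof.* Write $F_{I^\pm}=F_I\pm\Delta_I$ and $G_{I^\pm}=G_I\pm\Delta'_I$. Then $\frac12(\|F_{I^+}\|^2+\|F_{I^-}\|^2)=\|F_I\|^2+\|\Delta_I\|^2$. Telescoping over the $d$ scales gives $\mathbb E\|\Delta_I\|^2\le1/d$, and the same holds for $\Delta'_I$. Given $I$, the first expectation is $\langle F_{I^+},G_{I^-}\rangle$. This differs from $\langle F_I,G_I\rangle$ by at most $\|\Delta_I\|+\|\Delta'_I\|$. ∎

### 3.3 The Variable Gadget

**Structure.** For a value $a\in[n]$, put $a^0=a$ and $a^1=n+1-a$. The gadget of a variable $x$ has the following parts. Vertices with no stated weight are undeletable.

- For each level $p$ there is a *clock*. This is a path $z_0,y_1,z_1,\dots,y_n,z_n$ with even arcs in both directions. The terminal $t_p$ is joined in both directions to $z_0$ by even arcs, and to $z_n$ by odd arcs. Each $y_i$ has weight $w_x/r$.
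- For each pair $q>p$ and each *orientation* $o\in\{0,1\}$ there is an *$o$-hand*. This is a directed path $t_q,u_0,v_1,u_1,\dots,v_n,u_n,t_p$ in which only the last arc is odd. Each $v_i$ has weight $w_x\,\omega(q,p)$. We call it an *out-hand* of $q$ and an *in-hand* of $p$.
- Each vertex $u_i$ of this hand has two *links*, which are arcs with label $o$. One goes from $u_i$ to the vertex $z_{i'}$ of the clock of $q$. The other goes from the vertex $z_{i'}$ of the clock of $p$ to $u_i$. Here $i'=i$ if $o=0$, and $i'=n-i$ if $o=1$.

**Properties.** Let $S$ be a transversal of finite weight. It meets every clock and every hand. A clock or hand is *tight* if $S$ contains exactly one of its vertices, and the index of that vertex is then its *position*.

**Lemma 3.3.** *Fix a level $p$ and an orientation $o$, and consider the tight $o$-hands.*

1. *The position of an out-hand of $p$ is at most the position of any in-hand of $p$.*
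2. *If the clock of $p$ is tight with position $a$, then the out-hands of $p$ have positions at most $a^o$, and the in-hands have positions at least $a^o$.*

*Proof.* In each case, a violation gives an odd closed walk through $t_p$ that avoids $S$.

For (1), let the in-hand have the smaller position $j$. Follow the out-hand to $u_j$, take two links to the vertex $u_j$ of the in-hand, and follow the in-hand to $t_p$.

For (2), suppose that an out-hand has position above $a^o$. Follow it to $u_{a^o}$ and take the link to the clock. Return through $z_n$ if $o=0$, and through $z_0$ if $o=1$. Now suppose that an in-hand has position $j<a^o$. Enter the clock at $z_0$ if $o=0$, and at $z_n$ if $o=1$. Walk to $z_{j'}$, take the link to $u_j$, and follow the in-hand. ∎

We say that $x$ is *pinned to $a$ at $(p,o)$* if level $p$ has a tight out-hand and a tight in-hand of orientation $o$, both with position $a^o$. By Lemma 3.3(1), there is at most one such $a$. Let $\theta_x^o$ be the fraction of levels $p$ such that $x$ is pinned at $(p,o)$.

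**Lemma 3.4.** *The weight of $S$ in the gadget of $x$ is at least $w_x\bigl(4-\frac12(\theta^0_x+\theta^1_x)-10/\sqrt d\bigr)$.*

*Proof.* Let $s(q,p)\in\{0,1,2\}$ be the number of tight hands from $q$ to $p$. Let $\eta$ be the fraction of clocks that are not tight. The weight in question is at least $w_x(5+\eta-\mathbb E_\omega s)$, so it suffices to show that
$$\mathbb E_\omega s\le 1+\eta+\tfrac12(\theta_x^0+\theta_x^1)+10/\sqrt d. \tag{2}$$

A *firm path* is a decreasing sequence of one or more levels in which every consecutive pair has $s=2$. Suppose that its first and last clocks are tight, with positions $a$ and $b$. By Lemma 3.3, the positions of its $o$-hands are non-increasing, at most $a^o$, and at least $b^o$. Since $a^0+a^1=b^0+b^1$, we get $a=b$, and all these $o$-hands have position $a^o$.

We say that the levels on such a path are *anchored at $a$*. The value $a$ is unique, because two such paths through the same level can be spliced there. The conclusion of Lemma 3.3(2) holds at every level anchored at $a$. Indeed, if its clock is not tight, then the level is internal to the path, and Lemma 3.3(1) applies.

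A level that is not anchored does not have a tight clock. Call it *lower* if some firm path leads to it from a level with a tight clock, and *upper* otherwise. If $s(q,p)=2$, then $q$ is upper, or $p$ is lower, or both levels are anchored at the same value.

Let $\chi(p)\in\mathbb R^n$ be the $a$-th unit vector if $p$ is anchored at $a$, and zero if $p$ is not anchored. Let $\mathrm{out}_o(p)=\chi(p)$ if $p$ is anchored at $a$ and has a tight out-hand of orientation $o$ with position $a^o$. Otherwise let $\mathrm{out}_o(p)=0$. Define $\mathrm{in}_o$ in the same way using in-hands. A tight $o$-hand between two levels anchored at $a$ has position exactly $a^o$. Therefore
$$s(q,p)\le1+[q\text{ upper}]+[p\text{ lower}]+\sum_{o}\langle\mathrm{out}_o(q),\mathrm{in}_o(p)\rangle-\langle\chi(q),\chi(p)\rangle .$$
Apply Lemma 3.2 to the five non-constant terms, with total error at most $10/\sqrt d$. The two indicators contribute at most $\eta$.

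For the remaining terms, fix $I$, $o$ and $a$. Let $\mu,\alpha,\beta$ be the $a$-th coordinates of the averages of $\chi,\mathrm{out}_o,\mathrm{in}_o$ on $I$. Let $\nu$ be the fraction of levels $p\in I$ such that $x$ is pinned to $a$ at $(p,o)$. Then $\alpha+\beta\le\mu+\nu$, and so
$$\alpha\beta-\mu^2/2\le(\mu+\nu)^2/4-\mu^2/2\le\nu/2 .$$
Summing over $a$ and $o$ and averaging over $I$ gives (2). ∎

### 3.4 Reduction

We take the terminals and one gadget for each variable. For every constraint, every level $p$ and every orientation $o$, we add a *grid*. Let $x$ and $x'$ be the variables of the constraint.

The grid has vertices $g_{i,j}$ for $i,j\in[n]$, and even arcs $g_{i+1,j}\to g_{i,j}$ and $g_{i,j+1}\to g_{i,j}$. For every legal pair $(a,b)$, the vertex $g_{a^o,b^o}$ has weight $1/(4rm)$. All other grid vertices are undeletable. We attach the grid to all $o$-hands at level $p$ as follows.

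- Row $i$ has an even arc into $g_{i,n}$ from $u_{i-1}$ on each out-hand of $x$, and an even arc from $g_{i,1}$ to $u_i$ on each in-hand of $x$.
- Column $j$ has an odd arc into $g_{n,j}$ from $u_{j-1}$ on each out-hand of $x'$, and an odd arc from $g_{1,j}$ to $u_j$ on each in-hand of $x'$.

### 3.5 Correctness

**Lemma 3.5.** *If the BCSP instance has value 1, then there is a transversal of weight $7/2$.*

*Proof.* Fix a satisfying assignment. For a variable with value $a$, delete $y_a$ from each clock and $v_{a^o}$ from each $o$-hand. In a grid of orientation $o$ whose variables have values $a$ and $b$, delete $g_{i^*,j^*}$, where $(i^*,j^*)=(a^o,b^o)$. The clocks cost 1, the hands cost 2, and the $2rm$ grids cost $1/2$.

We give every remaining vertex a *height*, and every vertex of integer height a *color* in $\mathbb Z_2$, so that two conditions hold. No arc decreases the height. An arc between vertices of the same integer height has label equal to the sum of their colors. The vertices of non-integer height will lie in grids, which induce an acyclic subgraph. Hence no odd cycle remains.

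The terminal $t_p$ has height $p$ and color 0. The clock of level $p$ has height $p$, with color 0 before the deleted vertex and color 1 after it. A hand from $q$ to $p$ has height $q$ and color 0 before the deleted vertex, and height $p$ and color 1 after it. The colors of $u_i$ and $z_{i'}$ sum to $o$. So both conditions hold for the clocks, hands and links.

In a grid of level $p$, let
$$G_0=\{g_{i,j}: i<i^*,\text{ or } i=i^*\text{ and } j>j^*\},\qquad G_1=\{g_{i,j}: j<j^*,\text{ or } j=j^*\text{ and } i>i^*\}.$$
A vertex in both sets has height $p+\frac12$, and a vertex in neither has height $p-\frac12$. A vertex only in $G_\kappa$ has height $p$ and color $\kappa$. No remaining grid arc leaves $G_0$ or $G_1$, so the conditions hold inside the grid.

Consider an arc entering row $i$. If $i>i^*$, its tail has height at most $p-1$. Otherwise its tail has height $p$ and color 0, and its head is in $G_0$ or is deleted. Now consider an arc leaving row $i$. If $i<i^*$, its head has height at least $p+1$. Otherwise its head has height $p$ and color 1, and its tail is not in $G_0$. The conditions hold in all four cases. The columns are checked in the same way, with $G_1$ and odd labels. ∎

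**Lemma 3.6.** *If the BCSP instance has value at most $\delta$, then every transversal $S$ has weight at least $4-\delta/2-10/\sqrt d$.*

*Proof.* Fix $(p,o)$. Give the variables pinned at $(p,o)$ their pinned values, and give the others arbitrary values. Consider the grid at $(p,o)$ of a constraint on $x$ and $x'$.

If $x$ is pinned to $a$, then its two tight hands and row $a^o$ give an odd closed walk, so $S$ meets that row. Likewise, if $x'$ is pinned to $b$, then $S$ meets column $b^o$. A single deletable vertex can serve both purposes only if $(a,b)$ is legal.

The grids at $(p,o)$ therefore contain at least $\sum_{x\text{ pinned}}\deg(x)-\delta m$ vertices of $S$. Summing over $p$ and $o$, the weight of $S$ in all grids is at least $\sum_x\frac12w_x(\theta_x^0+\theta_x^1)-\delta/2$. Now add the bounds of Lemma 3.4. ∎

*Proof of Theorem 2.* Choose $\delta$ and $d$ with $\delta/2+10/\sqrt d<7\epsilon/2$. Multiply all weights by $\Lambda=8md\,4^d$, which makes them integers, and set $k=7\Lambda/2$. Remove the annotations as in Section 3.1. The parameter $k$ depends only on $m$ and $\epsilon$. By Lemmas 3.5 and 3.6, an algorithm with ratio $8/7-\epsilon$ would distinguish the two cases of Lemma 3.1. ∎

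## 4 Parameterized Approximation

In this section we prove Theorem 1. To *guess* an object means to branch over all possibilities. Every candidate output is checked, and the smallest valid one is returned. It is therefore enough to analyze a branch in which all guesses are correct. We use throughout that $(\log n)^{f(k)}\le f'(k)\,n$ for a suitable computable $f'$.

### 4.1 Ordered Instances

An *ordered instance* is a labeled digraph $D$ with distinct terminals $t_1,\dots,t_r$ that meet all odd closed walks. A *solution* is an arc set $Z$ such that $D-Z$ has no walk from $t_q$ to $t_p$ with $q>p$, and no odd closed walk through a terminal.

**Lemma 4.1.** *Given an ordered instance whose optimum is $k$, one can find a solution of size at most $8k/7$ in FPT time parameterized by $k+r$.*

*Proof of Theorem 1 from Lemma 4.1.* Split each vertex $v$ into an even arc $v^-v^+$, and turn each arc $uv$ into an odd arc $u^+v^-$. Deleting $u^+v^-$ is never better than deleting $v^-v^+$. Our task is thus to meet all odd closed walks with few arcs. Let $Z$ be an optimal arc set. Proposition 2.1 either rejects the input or gives a set $W$ of at most $2k$ vertices that meets all odd closed walks.

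Each strong component of $D-Z$ has a coloring $\kappa$ by $\mathbb Z_2$ with $\ell(uv)=\kappa(u)+\kappa(v)$ on its arcs. Guess the colors on $W$, the partition of $W$ by strong components, and the order of the classes in a topological ordering. Add 1 to the label of an arc for each of its ends that lies in $W$ and has color 1. This preserves the parity of every closed walk, and any two vertices of one class are now joined by an even walk in $D-Z$.

Identify the $p$-th class into a terminal $t_p$. We obtain an ordered instance with $r\le2k$, and $Z$ is a solution of it. Conversely, every solution meets all odd closed walks of the original digraph. Guess the optimum and apply Lemma 4.1. ∎

From now on, $D$ is an ordered instance with $m$ arcs, and $Z^*$ is an optimal solution, of size $k\ge1$. "FPT time" refers to the parameter $k+r$.

### 4.2 Configurations

Let $\Pi$ consist of the pairs $(p,\kappa)\in[r]\times\mathbb Z_2$ and the *thresholds* $\bar2,\dots,\bar r$. We call its elements *coordinates*, and partially order them by $(p-1,\kappa)<\bar p<(p,\kappa')$. Only $(p,0)$ and $(p,1)$ are incomparable. Put $(p,\kappa)+\ell=(p,\kappa+\ell)$ and $\bar p+\ell=\bar p$.

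The digraph $\hat D$ has vertex set $(V(D)\times\Pi)\cup\{s,s'\}$ and the following arcs:

- for each arc $a=uv$ and each $x\in\Pi$, a *copy* $a_x$ from $(u,x)$ to $(v,x+\ell(a))$;
- a *downward* arc from $(v,x)$ to $(v,y)$ whenever $y<x$;
- arcs $s\to(t_p,(p,0))$ and $(t_p,(p,1))\to s'$ for all $p$.

An $s$–$s'$ walk projects to a walk from $t_q$ to $t_p$, where either $q>p$, or $q=p$ and the walk is odd. Every such walk lifts to $\hat D$. So an arc set is a solution if and only if its copies form an $s$–$s'$ cut.

Let $\hat Z$ be a minimal cut among the copies of $Z^*$, so $|\hat Z|\le3rk$. Using Proposition 2.2, guess a set $A$ such that $\hat Z$ is a minimum cut of $\hat D+A$, and compute a maximum flow there. Each flow path contains exactly one arc of $\hat Z$, and no copy lies on two paths. Let $R^*$ be the set reachable from $s$ in $\hat D+A-\hat Z$. The arcs leaving $R^*$ are exactly those of $\hat Z$.

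We index the arcs of $Z^*$ by $k$ *slots*, writing $e^*$ for the arc of slot $e$. Guess the set $\Pi_e=\{x:e^*_x\in\hat Z\}$, which is nonempty by optimality. For each $x\in\Pi_e$, guess the flow path $P_{e,x}$ that contains $e^*_x$. A *candidate* of $e$ is an arc $a$ such that $a_x$ lies on $P_{e,x}$ for all $x\in\Pi_e$. Each of these paths gives a linear order $<_x$ on the candidates.

Since $R^*$ is closed under downward arcs, there are three kinds of slots.

- A *hand* has a threshold in $\Pi_e$. Its thresholds are the $\bar p$ with $\mathrm{bot}(e)<p\le\mathrm{top}(e)$, for two levels $\mathrm{bot}(e)$ and $\mathrm{top}(e)$.
- A *single* slot of level $p$ has $\Pi_e=\{(p,\kappa)\}$ for some $\kappa$.
- A *double* slot of level $p$ has $\Pi_e=\{(p,0),(p,1)\}$.

There are no other cases: if $\Pi_e$ contains pairs from two different levels, it contains the thresholds between them. Single and double slots are *local*. Let $h$ be the number of hands, $g_p$ the number of local slots of level $p$, and $g=\sum_pg_p=k-h$.

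The orders of a hand can be made to agree, by an argument like the one for linked edges in [10]. Discard every candidate $b$ for which there are a candidate $a$ and coordinates $y<x$ in $\Pi_e$ with $a<_xb$ and $b<_ya$. This does not discard $e^*$: if $a<_xe^*$, then the tails of $a_x$ and $a_y$ lie in $R^*$, so $a<_ye^*$. On the remaining candidates, comparable coordinates give the same order. A threshold is comparable with every coordinate, so each hand now has a single order, denoted by $<$.

**Definition 4.2.** A *configuration* is a vertex set $R$ of $\hat D+A$ with $s\in R$ and $s'\notin R$ that satisfies two conditions. The arcs leaving $R$ consist of one arc on each path $P_{e,x}$, and this arc is $a_x$ for a candidate $a$ of $e$. For a hand $e$, the candidate $a$ does not depend on $x$; we denote it by $R(e)$.

The set $R^*$ is a configuration. A configuration meets each flow path in a prefix. Let $\pi_R(v)$ be the largest $p$ with $(v,\bar p)\in R$, or 1 if there is none. Then $\pi_R(t_p)=p$, and the definitions give the following.

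**Observation 4.3.** *Let $R$ be a configuration.*

1. *Let $a=uv$ be a candidate of a hand $e$. If $a\le R(e)$, then $\pi_R(u)\ge\mathrm{top}(e)$. If $a<R(e)$, then also $\pi_R(v)\ge\mathrm{top}(e)$. If $a>R(e)$, then $\pi_R(u)\le\mathrm{bot}(e)$.*
2. *Every arc $uv$ with $\pi_R(u)\ge p>\pi_R(v)$ equals $R(e)$ for a hand $e$ with $\mathrm{bot}(e)<p\le\mathrm{top}(e)$.*

A *box* $\beta$ assigns to each hand an interval of its candidates. A configuration $R$ *lies in* $\beta$ if each $R(e)$ belongs to the assigned interval. A box is *live* if some configuration lies in it.

**Lemma 4.4.** *In polynomial time one can test whether a box is live and, if so, compute the inclusion-wise least and greatest configurations $R^-$ and $R^+$ that lie in it.*

*Proof.* These configurations are exactly the sets that contain $s$, avoid $s'$, and satisfy the following implications.

- Consider any arc other than the copies $a_x$ in which $x\in\Pi_e$ and $a$ is a candidate of $e$ permitted by the box. If its tail is in $R$, so is its head.
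- If a vertex of a flow path is in $R$, so is its predecessor on the path.
- For a candidate $a$ of a hand $e$, the tails of the copies $a_x$ with $x\in\Pi_e$ are all in $R$ or all outside $R$.

The least and greatest solutions of a system of implications are found by reachability. ∎

For a live box, write $\pi^\pm=\pi_{R^\pm}$ and $e^\pm=R^\pm(e)$. The *core* $D_p(\beta)$ is the subgraph of $D$ induced by
$$\{v:\pi^-(v)=\pi^+(v)=p\}.$$
Its only terminal is $t_p$. Let $c_p(\beta)$ be the minimum number of arcs that meet all odd closed walks of the core, and let $c(\beta)=\sum_pc_p(\beta)$.

### 4.3 Layered Sets and the First Solution

For candidates $a,b$ of a double slot, write $a\prec b$ if $a$ precedes $b$ in both orders. A set of candidates is *layered* if it is a union of $\prec$-chains such that elements of different chains are incomparable. The following encoding is that of Hatzel et al. [9].

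**Lemma 4.5.** *Suppose that for all but $j$ double slots $e$ we are given a layered set containing $e^*$. Then a solution of size at most $k+j$ can be found in FPT time.*

*Proof.* For each path $P_{e,x}$, create two variables ranging over the candidates of $e$. Order one by $<_x$ and the other by its reverse, and require them to be equal. Require all variables of a hand to be equal. For a double slot with a given layered set, require its variables to be equal and to lie in that set.

These constraints are partial bijections, and the monotone ones have no 3-grid minor. A 3-grid minor of a layered set would give $a\prec b$ and $a\prec b'$ with $b,b'$ incomparable, which is impossible.

Let $G'$ be $\hat D+A$ without the copies $a_x$, where $a$ is a candidate of some slot $e$ and $x\in\Pi_e$. The value chosen for a flow path splits it into a prefix and a suffix. For every ordered pair of flow paths, possibly equal, require that no vertex of the first prefix reaches a vertex of the second suffix in $G'$. This constraint is downward closed in the forward variable of the first path and the reversed variable of the second.

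The arcs of $Z^*$ satisfy all constraints, so Proposition 2.3 finds a satisfying assignment. The set reachable in $G'$ from its prefixes contains $s$ and avoids all suffixes. Only the chosen copies can leave this set, so the chosen arcs form a solution. There are at most $k+j$ of them. ∎

We now construct layered sets. Fix a digraph with a vertex $t$. For an arc set $T$, let $\rho(T)$ be the maximum number of arc-disjoint trails that start with an arc of $T$ and end at $t$. This is the rank function of a matroid on the arcs, namely a gammoid in the line digraph. By Menger's theorem, $\rho(T)$ is also the minimum number of arcs that meet all such trails. We write $\mathrm{cl}(T)$ for the span of $T$.

Let $M$ be a vertex set with $t\notin M$, and let $\partial M$ be the set of arcs leaving it. Every trail from $M$ to $t$ contains an arc of $\partial M$, and we call the first such arc its *first exit*. All arcs with tail in $M$ lie in $\mathrm{cl}(\partial M)$. The recursion in the next lemma is modeled on the enumeration of important separators [13].

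**Lemma 4.6.** *Given $T$ and $k$, one can compute in FPT time a set $\mathcal H(T)$ of at most $k^{k+1}$ trails ending at $t$, with the following property. If $t\notin M$, $|\partial M|\le k$, and all arcs of $T$ have their tails in $M$, then $T$ is spanned by the first exits of those trails of $\mathcal H(T)$ that start in $M$.*

*Proof.* If $\rho(T)>k$, put $\mathcal H(T)=\emptyset$. Otherwise take $\rho(T)$ arc-disjoint trails from $T$ to $t$. For each of them that is not contained in $\mathrm{cl}(T)$, let $a$ be its first arc outside $\mathrm{cl}(T)$, and add all trails of $\mathcal H(T\cup\{a\})$. The rank increases at each step, so we obtain at most $k+k^2+\dots+k^k$ trails.

We prove the property by downward induction on $\rho(T)$, which is at most $|\partial M|\le k$. The first exits of the $\rho(T)$ trails are independent, because the remaining parts of these trails are arc-disjoint. If all these exits lie in $\mathrm{cl}(T)$, they span $T$. Otherwise, on some trail the arc $a$ occurs no later than the first exit. Its tail is then in $M$, and we apply the induction hypothesis to $T\cup\{a\}$. ∎

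**Lemma 4.7.** *Given a box $\beta$ in which $R^*$ lies, one can find a solution of size at most $h+2g-c(\beta)$ in FPT time. Moreover, $c(\beta)\le g$.*

*Proof.* Fix a level $p$, and work in the core $D_p(\beta)$ with $t=t_p$. Until the last paragraph, we consider only double slots of level $p$, and only their candidates inside the core. Candidates of different slots are treated as different objects.

*The optimum inside the core.* Since $R^-\subseteq R^*\subseteq R^+$, the function $\pi_{R^*}$ equals $p$ on the core. Hence no arc $e^*$ of a hand lies in the core. Let $L$ be the set of arcs $e^*$ in the core that belong to local slots of level $p$. If a copy of a core arc at coordinate $(p,0)$ or $(p,1)$ leaves $R^*$, then that arc is in $L$. Thus $L$ meets all odd closed walks of the core, and $c_p(\beta)\le g_p$.

Let $M$ be the set of core vertices $v$ such that both $(v,(p,0))$ and $(v,(p,1))$ lie in $R^*$. Then $t\notin M$ and $\partial M\subseteq L$. Every arc of $L$ that belongs to a double slot lies in $\partial M$. Furthermore, for a candidate $a$ of a double slot $e$,
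$$\text{the tail of }a\text{ is in }M\iff a\preceq e^*. \tag{3}$$

For such a candidate, let $T_a=\{b:b\preceq a\}$, and call $\rho(T_a)$ the *rank* of $a$. Let $U_0$ be the set of candidates of rank at most $k$. By (3), it contains every arc of $L$ that belongs to a double slot. Write $b\sqsubset a$ if $b\prec a$ and the two have the same slot and the same rank. In that case $T_b\subseteq T_a$ and these sets have equal rank, so
$$b\sqsubset a\implies a\in\mathrm{cl}(T_b). \tag{4}$$

*Stages.* We compute sets $U_0,U_1,\dots,U_k$, where $U_i\subseteq U_0$ is partitioned into $w_i$ chains of $\sqsubset$. We start with singleton chains, so $w_0\le km$. Put
$$\tau=\bigl\lceil4k^{k+3}(1+\ln km)(km)^{1/k}\bigr\rceil .$$
For $a\in U_i$, let $N_i(a)$ be the set of chains of stage $i$ that contain an element $b\sqsubset a$. Call $a$ *light at stage $i$* if $|N_i(a)|<\tau$, and *heavy* otherwise.

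The greedy hitting set algorithm selects at most $(1+\ln km)\,w_i/\tau$ chains, including one from $N_i(a)$ for every heavy $a$. For each selected chain, let $b$ be its least element, and consider each trail $P\in\mathcal H(T_b)$. Put a candidate $a\in U_0$ into $U_{i+1}$ if $a$ lies on $P$ and every earlier candidate of the same slot on $P$ is $\prec a$.

One trail contributes at most one chain for each slot and rank, and so at most $2k^2$ chains. We remove repetitions to obtain a partition of $U_{i+1}$. This gives $w_{i+1}\le w_i/(2(km)^{1/k})$, and therefore $U_k=\emptyset$.

*Enough arcs are light.* Let $K$ consist of the arcs of $\partial M$ that belong to single slots or are light at some stage. We show by downward induction on $i$ that $e^*\in\mathrm{cl}(K)$ for every double slot $e$ with $e^*\in U_i$.

This is clear if $e^*$ is light at stage $i$. Otherwise, some selected chain has least element $b\sqsubset e^*$. By (3), all arcs of $T_b$ have their tails in $M$. By (4) and Lemma 4.6, the arc $e^*$ is spanned by first exits of trails in $\mathcal H(T_b)$ that start in $M$.

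Each such exit is the arc $f^*$ of a local slot $f$. If $f$ is single, then $f^*\in K$. If $f$ is double, then all earlier candidates of $f$ on the trail have their tails in $M$. By (3) they are $\prec f^*$, so $f^*\in U_{i+1}$, and $f^*\in\mathrm{cl}(K)$ by induction. This proves the claim.

Taking $i=0$ gives $\rho(\partial M)\le|K|$. So some set of at most $|K|$ arcs meets all walks from $M$ to $t$. Together with $L\setminus\partial M$, it meets every odd closed walk of the core: such a walk passes through $t$, and if it avoids $M$, then it uses an arc of $L\setminus\partial M$. The arcs of $L\setminus\partial M$ belong to single slots. Consequently, $e^*$ is light at some stage for all but at most $g_p-c_p(\beta)$ double slots $e$ of level $p$.

*Light candidates lie in few layered sets.* Number the chains of each stage by distinct integers in $[km]$. Fix a slot, a stage $i$, a rank, a prime and a residue modulo this prime. Take the candidates $a\in U_i$ of this slot and rank such that the chain of $a$ has the given residue and no other chain of $N_i(a)$ does. This set is layered. Indeed, if it contains $b\prec a$, then the chain of $b$ is in $N_i(a)$ and has the given residue, so it is the chain of $a$.

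Let $a$ be light at stage $i$. Consider the differences between the number of its chain and the numbers of the other chains in $N_i(a)$. Their product has at most $\tau\log_2km$ distinct prime factors. So one of the first $\lfloor\tau\log_2km\rfloor+1$ primes divides none of them, and $a$ lies in a set defined by that prime. We thus obtain, for each slot, a list of $(k\tau\log 2km)^{O(1)}$ layered sets that covers its light candidates.

Do this for all levels. For each double slot $e$, guess a set in its list that contains $e^*$, or guess that there is none. The number of guesses is $(k\tau\log2km)^{O(k)}$, which is FPT because $\tau^k\le k^{O(k^2)}(1+\ln km)^k\,km\cdot 2^{O(k)}$. Apply Lemma 4.5 with $j\le g-c(\beta)$. ∎

When $r=1$, there are no hands and the only core is $D$ itself. Then $c(\beta)=g=k$, and Lemma 4.7 finds an optimal solution. This recovers the one-terminal algorithm of [12]. Every core is a one-terminal instance, so we obtain the following.

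**Corollary 4.8.** *For a live box $\beta$, one can decide in FPT time whether $c_p(\beta)\le k$. If so, one can find $c_p(\beta)$ arcs that meet all odd closed walks of $D_p(\beta)$.*

### 4.4 Lines of Boxes and the Other Two Solutions

A *line* is a sequence of live boxes $\beta_j$ with a common vector $(c_1,\dots,c_r)\in\{0,\dots,k\}^r$, such that every hand is *rising* or *falling*. This means that its intervals are pairwise disjoint and occur in increasing, respectively decreasing, order.

Put $c=\sum_pc_p$. Write $\pi_j^\pm$ and $e_j^\pm$ for the objects of $\beta_j$, and let $Y_{j,p}$ be the arc set that Corollary 4.8 gives for $D_p(\beta_j)$. Both constructions use the following fact.

**Observation 4.9.** *Let $X$ be an arc set, and let $B_1=V(D),B_2,\dots,B_r$ be vertex sets with $t_p\in B_p$ and $t_p\notin B_q$ for $q>p$. Suppose that every arc of $D-X$ leaving $B_p$ has its head in some $B_q$ with $q>p$. Then $D-X$ has no walk from $t_q$ to $t_p$ with $q>p$. Moreover, every closed walk of $D-X$ through $t_p$ stays in $B_p$ and avoids $B_q$ for all $q>p$.*

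Indeed, $\max\{p:v\in B_p\}$ does not decrease along the arcs of $D-X$.

**Lemma 4.10.** *From a line $\beta_1,\dots,\beta_r$ one can compute a solution of size at most $\frac32h+c$.*

*Proof.* By reversing the line if necessary, we may assume that at most $h/2$ hands are falling. Let
$$X=\{e^-_{\mathrm{top}(e)}:e\text{ rising}\}\cup\{e_r^-,\,e_1^+:e\text{ falling}\},\qquad B_p=\{v:\pi_j^-(v)\ge p\text{ for all }j\ge p\}.$$
We claim that $X\cup\bigcup_pY_{p,p}$ is a solution.

Let $uv$ leave $B_p$. By Observation 4.3(2), it equals $e_j^-$ for some $j\ge p$ and some hand with $\mathrm{bot}(e)<p\le\mathrm{top}(e)$. Since $u\in B_p$, Observation 4.3(1) gives $e_j^-\le e_i^-$ for all $i\ge p$. If $e$ is falling, then $j=r$ and $uv\in X$. If $e$ is rising, then $j=p$. In that case either $\mathrm{top}(e)=p$ and $uv\in X$, or $\mathrm{top}(e)>p$ and $v\in B_{\mathrm{top}(e)}$. So Observation 4.9 applies.

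Let $W$ be a closed walk of $D-X$ through $t_p$. It stays in $B_p$, so $\pi_p^-\ge p$ on $W$. We show that it also stays in the set
$$C=\{v:\pi_j^+(v)\le p\text{ for all }j\le p\},$$
which contains $t_p$. Otherwise some arc $uv$ of $W$ enters $C$. This arc equals $e_j^+$ for some $j\le p$ and some hand with $\mathrm{top}(e)>p$. If $e$ is rising, then $v\in B_{\mathrm{top}(e)}$, which $W$ avoids. If $e$ is falling, then $v\in C$ forces $e_j^+\ge e_1^+$, so $j=1$ and $uv\in X$. Both cases are impossible.

Hence $W$ lies in $D_p(\beta_p)$. If it is odd, it meets $Y_{p,p}$. ∎

The last solution needs a more regular line. Let $K_{j,p}$ be the set of pairs $(v,\kappa)$ such that $D_p(\beta_j)-Y_{j,p}$ has a walk of parity $\kappa$ from $t_p$ to $v$. Let
$$F_{j,p}=Y_{j,p}\cup\{e_j^-:\mathrm{top}(e)=p\}.$$
A line is *homogeneous* if the following holds for all $j$, $p$, $\kappa$ and all arcs $a=uv\in F_{j,p}$. Each of the statements "$a\in F_{i,p}$" and "$(u,\kappa)\in K_{i,p}$" has the same truth value for all $i<j$, and the same truth value for all $i>j$.

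**Lemma 4.11.** *From a homogeneous line of $4r$ boxes one can compute a solution of size at most $h+2c$.*

*Proof.* Index the boxes by $\pm1,\dots,\pm2r$ in the natural order. Let $X$ contain one arc for each hand $e$, namely $e^-_{2\,\mathrm{top}(e)-1}$ if $e$ is rising, and $e^-_{1-2\,\mathrm{top}(e)}$ if $e$ is falling. We claim that
$$Z=X\cup\bigcup_p\,(Y_{1-2p,\,p}\cup Y_{2p-1,\,p})$$
is a solution. The construction is unchanged by reversing the line, which exchanges rising and falling hands. Put
$$B_p=\{v:\pi^-_{1-2p}(v)\ge p\ \text{ or }\ \pi^-_{2p-1}(v)\ge p\}.$$

An arc leaving $B_p$ equals $e_j^-$ with $j=\pm(2p-1)$ and $\mathrm{top}(e)\ge p$. By symmetry, assume that $e$ is rising. Then $j=2p-1$, since otherwise the head would be in $B_p$. Either $\mathrm{top}(e)=p$ and the arc is in $X$, or $\mathrm{top}(e)>p$ and its head is in $B_{\mathrm{top}(e)}$. So Observation 4.9 applies.

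Suppose that $D-Z$ has an odd closed walk $W$ through $t_p$. Let $j_1<j_2<j_3<j_4$ be the indices $-2p,\ 1-2p,\ 2p-1,\ 2p$. We omit the subscript $p$ from $K$, $F$ and $Y$. Let $j$ be any of these four indices.

We first show that $\pi_j^+\le p$ on $W$. Otherwise $W$ contains an arc $e_j^+$ with $\mathrm{top}(e)>p$. Since $|j|<2\,\mathrm{top}(e)-1$, the head of this arc is in $B_{\mathrm{top}(e)}$, which $W$ avoids.

It follows that an arc of $W$ that leaves $D_p(\beta_j)$ decreases $\pi_j^-$ from $p$ to a smaller value. By Observation 4.3, it equals $e_j^-$ for a hand with $\mathrm{top}(e)=p$. Therefore every arc $a=uv$ of $W$ satisfies
$$(u,\kappa)\in K_j\ \text{ and }\ (v,\kappa+\ell(a))\notin K_j\implies a\in F_j. \tag{5}$$

The set $K=(K_{j_1}\cap K_{j_2})\cup(K_{j_3}\cap K_{j_4})$ contains $(t_p,0)$ but not $(t_p,1)$. Hence $W$ has an arc $a=uv$ such that, for some $\kappa$, we have $(u,\kappa)\in K$ and $(v,\kappa+\ell(a))\notin K$. By symmetry, assume that $(u,\kappa)\in K_{j_3}\cap K_{j_4}$. By (5), $a\in F_{j_3}\cup F_{j_4}$.

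Suppose that $a\in F_{j_3}$. Since $a\notin Z$, it equals $e^-_{j_3}$ for a falling hand with $\mathrm{top}(e)=p$. Then $a>e^-_{j_4}$, so $\pi^-_{j_4}(u)<p$. This contradicts $(u,\kappa)\in K_{j_4}$.

So $a\in F_{j_4}\setminus F_{j_3}$. Homogeneity gives $(u,\kappa)\in K_{j_1}\cap K_{j_2}$ and $a\notin F_{j_1}\cup F_{j_2}$. By (5), we get $(v,\kappa+\ell(a))\in K_{j_1}\cap K_{j_2}\subseteq K$, a contradiction. ∎

**Lemma 4.12.** *There is a computable $N=N(k,r)$ with the following property. Suppose that $N$ live boxes have the same vector $(c_1,\dots,c_r)\in\{0,\dots,k\}^r$, and that for every hand their intervals are pairwise disjoint. Then they contain a homogeneous line of $4r$ boxes.*

*Proof.* Number the boxes arbitrarily. List each $F_{j,p}$ by writing first the arcs of $Y_{j,p}$ and then the hand arcs in the order of their slots. Color each pair $i<j$ by the following data: the relative order of the two intervals of each hand, and the truth values in the definition of homogeneity, for every entry of the lists of either box with respect to the other box. The number of colors is bounded in terms of $k$ and $r$. Ramsey's theorem gives a monochromatic set of $4r$ boxes, which is a homogeneous line. ∎

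### 4.5 The Algorithm

*Proof of Lemma 4.1.* We use induction on $k$, the case $k=0$ being trivial. Make the guesses of Section 4.2. For each hand $e$ we maintain an interval $J_e$ that contains $e^*$ and initially consists of all candidates. Put $\sigma=\lceil m^{1/k}\rceil$, and repeat the following steps.

1. If some $J_e$ consists of one arc, then this arc belongs to $Z^*$. Delete it, solve the remaining instance recursively with optimum $k-1$, and add the arc to the result. The total size is at most $1+8(k-1)/7\le8k/7$. Stop.
2. Split each $J_e$ into at most $\sigma$ intervals of size at most $\lceil|J_e|/\sigma\rceil$. This defines at most $\sigma^k\le2^km$ boxes, and $R^*$ lies in one of them, say $\beta^*$. For every live box, run the algorithms of Lemma 4.7 and Corollary 4.8. Guess the vector $(c_p(\beta^*))_{p\in[r]}$, whose entries are at most $k$ by Lemma 4.7.
3. Greedily choose a maximal family of live boxes that have this vector and whose intervals are pairwise disjoint for every hand. If the family has at least $N$ boxes, use Lemma 4.12 to extract a homogeneous line, apply Lemmas 4.10 and 4.11, and stop. If $h=0$, we use as the line the unique box repeated $4r$ times.
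4. Otherwise, by maximality, $\beta^*$ shares the interval of some hand $e$ with a member of the family. Guess this hand and this member, for which there are at most $kN$ choices. Replace $J_e$ by the shared interval, and return to Step 1.

Suppose that we stop in Step 3, and let $c=c(\beta^*)$. Lemma 4.7 for $\beta^*$, together with Lemmas 4.10 and 4.11, gives the three solutions in (1). The smallest of them has size at most
$$\frac{4(h+2g-c)+2\bigl(\frac32h+c\bigr)+(h+2c)}7=\frac{8(h+g)}7=\frac{8k}7 .$$

It remains to bound the running time. Since $\sigma^k\ge m$, an interval that has been replaced $k$ times consists of one arc. So Step 4 is executed at most $k^2$ times between recursive calls, and the recursion has depth at most $k$. Each guess on which the recursion branches has at most $f_1(k,r)(\log |\hat D|)^{f_1(k,r)}$ options, for a computable $f_1$. The branching tree therefore has FPT size.

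At each node we examine at most $2^km$ boxes. The subroutines run for them take FPT time and do not call the main recursion. Hence the total running time is FPT. ∎

## 5 Conclusion

Under PIH, the best ratio achievable for DOCT in FPT time is exactly $8/7$. Three questions remain.

- Can Theorem 2 be proved from FPT ≠ W[1] alone? By our reduction, it would suffice to prove that the gap problem in PIH is W[1]-hard.
- The function $f$ in Theorem 1 is very large, because of Proposition 2.3 and Ramsey's theorem. Can ratio $8/7$, or any ratio below 2, be achieved in time $2^{k^{O(1)}}n^{O(1)}$?
- Directed Multicut with four terminal pairs is also W[1]-hard [15]. Do similar methods determine its approximation threshold?
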